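\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\K{\mathcal{K}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}
\def\Rm{{\rm Rm}}

\title[Ricci flow through singularities]{A consistent numerical solution of the three-dimensional Ricci flow converges through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a time-stepping method with surgery for the Ricci flow on a closed three-manifold converges, past all singular times, to the canonical Ricci flow through singularities. The order of convergence is the same as for a smooth solution. As a consequence, the flow through singularities can be computed in time polynomial in the inverse of the accuracy.
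\end{abstract}

\maketitle

\section{Introduction}

The Ricci flow
\begin{equation}\label{RF}
\partial_t g=-2\,{\rm Ric}(g),\qquad g(0)=g^0,
\end{equation}
was introduced by Hamilton \cite{Ham82} and is the main tool in Perelman's proof of the geometrization conjecture \cite{Per1,Per2}. On a closed three-manifold it may become singular in finite time, and Perelman continued it by surgery. Kleiner and Lott \cite{KL17} constructed a flow through singularities by letting the surgery scale tend to zero. Bamler and Kleiner \cite{BK} proved that this flow is unique and depends continuously on $g^0$. Thus \eqref{RF} has a canonical global solution.

Numerical methods for \eqref{RF} include finite differences under rotational symmetry \cite{GI}, simplicial and piecewise flat flows \cite{MMAGY,CM}, and finite element methods. For the latter, error estimates for smooth solutions were recently obtained by Gao, Gawlik and Li \cite{GGL}. Alsing, Miller and Yau \cite{AMY} continued a computed neckpinch by discrete surgery. To our knowledge, no discretization has been proved to approximate the canonical solution after its first singular time. This raises the question of whether the solution can be approximated at an algebraic rate when nothing is assumed about its singularities.

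We show that it can. We give a surgery rule at a length scale $h$ that may be combined with any one-step solver with step size $\tau\sim h^2$. If the local error of the solver is at most $h^{p+2}$ and $p$ is large, then the global error is $O(h^p)$ wherever the curvature is bounded, at every time. We also give a fully discrete solver of polynomial cost.

Since the curvature reaches the order $h^{-2}$, Gronwall's inequality amplifies errors by $\exp(CT/h^2)$. We use instead the strong stability theorem of \cite{BK}. That theorem compares two flows which solve \eqref{RF} exactly outside their almost singular regions and which both have canonical neighborhoods below a common scale. A numerical solution violates \eqref{RF} everywhere and at every step, and is not known to have canonical neighborhoods. We therefore restart the exact flow from every numerical time level, as in the classical analysis of one-step methods \cite{HNW}. The main task is to show that all the restarted flows have canonical neighborhoods below a scale independent of $h$. This regularity and the error estimate are proved in a single induction on the time level, a technique used for the Navier--Stokes equations in \cite{Li}. The blow-up argument is adapted from \cite[\S12.1]{Per1}, and surgery before the singular time is as in \cite{B+}.

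Several constants below come from compactness arguments and are not explicit. We do not claim that the method is practical, or that the schemes in \cite{AMY,CM,MMAGY} satisfy its hypotheses.

\section{Notations and main results}

All manifolds are orientable, and closed manifolds may be disconnected or empty. We write $R$ for the scalar curvature and put
$$
\rho=|\Rm|^{-1/2},\qquad \rho_1=\min(\rho,1).
$$
The \emph{distortion} of an embedding $\Phi$ of $(U,g)$ into $(N',g')$ is the function $|\Phi^*g'-g|_g$.

A \emph{$\kappa$-solution} is a complete, nonflat, ancient three-dimensional Ricci flow which has bounded nonnegative curvature and is $\kappa$-noncollapsed at all scales. The round cylinder and the Bryant soliton are examples. As in \cite{BK}, a point $x$ is called \emph{$\eps$-canonical} if a neighborhood of $x$ is, after scaling, $\eps$-close in $C^{[1/\eps]}$ to a ball $B(\bar x,1/\eps)$ in a time slice of a $\kappa$-solution, where $x$ corresponds to $\bar x$ and $|\Rm|(\bar x)=1$. A flow is \emph{$\eps$-canonical below scale $r$} if all its points with $\rho<r$ are $\eps$-canonical.

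For a closed Riemannian three-manifold $(M,g^0)$, let $\M$ be the singular Ricci flow of \cite{KL17,BK} starting from it. This is a smooth spacetime whose time slices $(\M_t,g)$, which may be incomplete, evolve by \eqref{RF}. For every $T$, $\sigma$ and $\eps$ it has the following properties.
\begin{itemize}
\item The set $\{\rho\ge\sigma\}\cap\M_{[0,T]}$ is compact.
\item The Hamilton--Ivey pinching estimate holds.
\item $\M_{[0,T]}$ is $\eps$-canonical below some positive scale.
\end{itemize}

The method has a length scale $h$ and fixed parameters $\gamma,\delta,D,\theta$. We set
$$
m=[2/\delta]+5,\qquad \tau=\theta h^2,\qquad t_j=j\tau .
$$
A \emph{$\delta$-neck} is an embedding of $S^2\times(-1/\delta,1/\delta)$ along which $h^{-2}$ times the metric is $\delta$-close in $C^{[1/\delta]}$ to the unit cylinder $\bar g=dz^2+g_{S^2}$. Its \emph{central sphere} is $\{z=0\}$. Starting from $(N_{-1},g_0^-)=(M,g^0)$, we carry out three steps for $j=0,1,\dots$.

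\begin{itemize}
\item[(A)] Choose a smooth metric $\tilde g_j$ on $N_{j-1}$ such that, in the norm defined by $g_j^-$,
\begin{equation}\label{cons}
\|\tilde g_j-g_j^-\|_{C^m}\le h^{p+2}.
\end{equation}
\item[(B)] Choose disjoint $\delta$-necks of $\tilde g_j$ such that every $(\delta/2)$-neck meets one of them. Their central spheres divide $N_{j-1}$ into pieces. Discard the pieces with $\sup R>2Dh^{-2}$, keep those with $\sup R<Dh^{-2}$, and treat the others in either way. Along each sphere between a kept and a discarded piece, attach the cap with parameter $\gamma$ of Lemma \ref{cap}. Call the result $(N_j,g_j)$.
\item[(C)] Let $g_{j+1}^-$ be the value at time $\tau$ of the Ricci flow starting from $g_j$.
\end{itemize}
The numerical solution is the sequence $(N_j,g_j)$. The metrics $g_j^-$ are never computed. A solver passes directly from $g_{j-1}$ to $\tilde g_j$, up to a diffeomorphism, and \eqref{cons} is a bound on its local error.

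\begin{theorem}\label{main}
There is an absolute constant $p_0$ with the following property. For every closed three-manifold $M$ and every $p\ge p_0$, there are parameters $\gamma,\delta,D,\theta_0$ such that the following holds. For every smooth metric $g^0$ on $M$, every $T>0$ and every $\theta\in(0,\theta_0]$, there are constants $h_0,C>0$ such that, when $h\le h_0$ and $t_j\le T$, any sequence of choices in {\rm(A)--(B)} satisfies:
\begin{itemize}
\item[(i)] The flow in {\rm(C)} exists and is smooth.
\item[(ii)] There is an embedding $\Psi_j$ of $\{x\in\M_{t_j}:|\Rm|(x)<h^{-1}\}$ into $N_j$ with
\begin{equation}\label{error}
|\Psi_j^*g_j-g|\le Ch^p\,(1+|\Rm|)^{1+p/2}.
\end{equation}
\item[(iii)] Outside the image of $\Psi_j$, the metric $g_j$ has $|\Rm|\ge (Ch)^{-1}$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{algo}
Given $M$ and $p\ge p_0$, there is an algorithm with the following property. Suppose that $g^0$ is given in a finite atlas whose transition maps and metric coefficients can be evaluated to accuracy $\beta$ in time polynomial in $1/\beta$. Then, for each $T$ and all sufficiently small $h$, the algorithm produces a numerical solution as in Theorem \ref{main}, for $t_j\le T$, with a number of bit operations polynomial in $1/h$.
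\end{theorem}

\begin{remark}
Take $h$ to be a small multiple of $\beta$. Then the part of $\M_{t_j}$ where $|\Rm|\le1/\beta$ is obtained with distortion at most $\beta$, in time polynomial in $1/\beta$. By (iii), the output contains no spurious region of moderate curvature.
\end{remark}

\begin{remark}
The factor $h^p$ in \eqref{error} has the order of the sum of the local errors. It cannot be improved, even on a flat torus, where (A) may multiply the metric by $1+ch^{p+2}$ at every step. Thus the singularities cause no loss of order.
\end{remark}

\begin{remark}
No symmetry or nondegeneracy is assumed, and the number of singular times plays no role. The times $t_j$ may themselves be singular.
\end{remark}

\section{Proof of Theorem \ref{main}}

We use the following special case of the strong stability theorem of Bamler and Kleiner.

\begin{theorem}[{\cite[Theorem 1.7]{BK}}]\label{BKthm}
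There is $\underline E$ such that, for $E\ge\underline E$ and $S>0$, there are $\eps_{\rm can}(E)>0$ and $\eps_*(E,S)>0$ with the following property. Let $0<r\le1$. Let $\M,\M'$ be singular Ricci flows, restricted to $[0,S]$, which are $\eps_{\rm can}$-canonical below scale $1$. Suppose that an open subset of $\M_0$ containing $\{\rho>\eps_*r\}$ embeds into $\M'_0$ with distortion at most $\eps_*r^{2E}$. Then $\{\rho>r\}\subset\M$ has a time-preserving embedding into $\M'$ with distortion at most $r^{2E}(1+|\Rm|)^E$.
\end{theorem}

Put $p_0=\max(6,2\underline E)$ and $E=1+p/2$. Fix $\eps\le\eps_{\rm can}(E)/2$ so small that the following standard facts hold for every connected three-manifold $Z$ of nonnegative sectional curvature; see \cite[\S52]{KL08} and \cite[Chapters 2, 4, 10 and the Appendix]{MT}.
\begin{itemize}
\item[(F1)] Suppose that a minimizing geodesic of finite length consists of $3\eps$-canonical points and that $R\to\infty$ along it. Then it contains points $z_k$ with $\rho(z_k)\to0$ such that the balls $B(z_k,c\rho(z_k))$, rescaled by $\rho(z_k)^{-1}$, converge to an open subset of a nonflat metric cone. No such subset is the final slice of a nonnegatively curved Ricci flow.
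\item[(F2)] If $Z$ is complete and all its points are $3\eps$-canonical, then its curvature is bounded.
\item[(F3)] In the situation of (F2), a ball of radius $L\ge\lambda$ on which $\rho\le\lambda$ has volume at most $C\lambda^2L$. Indeed, it is covered by a chain of necks and at most two caps, unless $Z$ has diameter at most $C\lambda$.
\end{itemize}

Until Section \ref{global}, the constants $C,c$ depend only on $M$ and $p$, unless indicated otherwise. After a parabolic rescaling, which we apply also to $h$, we may assume that $T\ge1$, that $|\Rm|+|\nabla\Rm|$ is as small as we wish for $g^0$, and that
\begin{equation}\label{norm}
\M_{[0,2T]}\ \text{is $(\eps/4)$-canonical below scale $4$.}
\end{equation}
The right side of \eqref{cons} becomes $\eta=A_0h^{p+2}$, where $A_0$ depends on the scaling factor. Since $p\ge6$, we may assume throughout that $h$ is small and
\begin{equation}\label{small}
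(T/\tau+1)\,\eta\,Dh^{-2}\le h .
\end{equation}

Let $\M^j$ be the singular Ricci flow starting from $(N_j,g_j)$ at time $t_j$, and let $\M^{-1}=\M$. The \emph{hybrid flow} $Y^j$ equals $\M^k$ on $[t_k,t_{k+1})$ for $0\le k<j$, and equals $\M^j$ on $[t_j,2T]$. We put $Y^{-1}=\M$.

A point of a hybrid flow is \emph{traced} backward along the flow and, at the times $t_k$, through the identity of the kept pieces. At these times the metric jumps by at most $\eta$ in $C^m$. The points of the caps in $N_k$ are called \emph{new}, and cannot be traced further. We say that $Y^j$ is \emph{controlled up to time $s$} if it is $2\eps$-canonical below scale $1$ on $[0,s]$.

\subsection{Surgery and local estimates}

We use Hamilton's conformal bending \cite{Ham97}, but close the neck with a long piece of the Bryant soliton, which also models the recovery from a neckpinch \cite{ACK}. In this way the new points are themselves canonical.

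\begin{lemma}\label{cap}
For small $\gamma>0$ there are $\delta=\delta(\gamma)\le\gamma$, a constant $D(\gamma)$, and a rule for replacing the half $z>0$ of a $\delta$-neck by a smooth ball, called the cap, with the following properties.
\begin{itemize}
\item[(a)] At each point of the cap, either the curvature is positive, or $R$ and the least eigenvalue of $\Rm$ are at least their values at a point of the neck.
\item[(b)] On the cap, $c(\gamma)h\le\rho\le Ch$ and $R\le D(\gamma)h^{-2}$. The cap has smaller volume than the half neck and has diameter at most $h/(10\delta)$. At its tip all sectional curvatures are equal and positive.
\item[(c)] As $\gamma\to0$, the capped necks, based at points of the caps and scaled so that $\rho=1$ there, subconverge smoothly to the Bryant soliton or the cylinder.
\end{itemize}
\end{lemma}

\begin{proof}
Take $h=1$. Let $f(z)=-\gamma e^{-1/z}$ for $z>0$ and $f=0$ for $z\le0$. Given a small absolute constant $c_0$, fix $z_0>0$ such that $f''<0$ and $|f|+|f'|\le c_0|f''|$ on $(0,3z_0]$. In the arclength variable, $e^{2f}\bar g=ds^2+\varphi_1(s)^2g_{S^2}$. On $z_0\le z\le3z_0$, both $-\varphi_1'$ and $-\varphi_1''$ are comparable to $\gamma$.

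The slope of the Bryant profile, oriented towards the tip, takes all values in $(-1,0)$. Scale and translate this profile to a function $\varphi_B$ with the same value and slope as $\varphi_1$ at $z=3z_0$. The soliton is asymptotic to a paraboloid, so the derivatives of $\varphi_B$ of order at least two are $O(\gamma^2)$ near this point. On $2z_0\le z\le3z_0$, continue $\varphi_1$ by solving
$$
\varphi''=(1-\chi)\varphi_1''+\chi\varphi_B''+b_1w_1+b_2w_2 .
$$
Here $\chi$ rises from $0$ to $1$ within a final subinterval of length $\ell$, and $w_1,w_2$ are fixed bump functions with disjoint supports in the first half of the interval. Choose $b_1,b_2=O(\ell\gamma)$ so that $\varphi=\varphi_B$ near $z=3z_0$, and let $\varphi=\varphi_B$ from there on. For a small fixed $\ell$ we have $\varphi''<0$. This defines a model cap which has positive curvature for $z>0$ and satisfies (c).

Let $g'$ be the metric of the neck. On $z\le2z_0$ use $e^{2f}(\chi_1g'+(1-\chi_1)\bar g)$, where $\chi_1=1$ for $z\le z_0$ and $\chi_1=0$ near $2z_0$. Beyond this use the model. For small $\delta$ the curvature is positive on $z\ge z_0$. On $0<z\le z_0$, the formula for a conformal change shows that the sectional curvature of a plane $\pi$ changes by
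$$
|f''|\,\big(|dz_{|\pi}|^2+O(c_0)\big).
$$
Hence $R$ increases. The new metric is nearly cylindrical there, so its least curved plane nearly contains $\partial_z$. Hence the least sectional curvature increases too. This proves (a). Decreasing $\delta$ gives (b) and (c).
\end{proof}

From now on $\delta=\delta(\gamma)$, $D\ge\max(D(\gamma),10)$ and $\theta\le\theta_0=c/D$, with $c$ small. We need a pinching condition that tolerates the jumps. Let $\lambda\ge\mu\ge\nu$ be the eigenvalues of $\Rm$, normalized to have sum $R$. Let $F$ be the inverse of the increasing convex function $x(\frac12\log x-3)$ on $[e^5,\infty)$, and set
$$
\K=\{\Rm:\ R\ge-3,\ -\nu\le F(R)\}.
$$

\begin{lemma}\label{pinch}
For $t_j\le T$, the flow in {\rm(C)} exists and has $|\Rm|\le CDh^{-2}$. Moreover $\Rm\in2\K$ on $Y^j$, and ${\rm vol}(N_j)\le2e^{6T}{\rm vol}(M)$.
\end{lemma}

\begin{proof}
The set $\K$ is closed and convex, and contains a neighborhood of $0$. Consider Hamilton's equations $\dot\lambda=\lambda^2+\mu\nu$, etc. Along them $\dot R\ge0$ and, when $X=-\nu>0$,
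$$
\frac{d}{dt}\frac RX=\frac{\lambda^2(\mu+X)+\mu^2(\lambda+X)}{X^2}\ge0 .
$$
The quantity $R/X-\log X$ is nondecreasing as well \cite[\S24]{Ham95}. So is $R/X-\frac12\log X$, and therefore each set $a\K$, $a>0$, is invariant.

The Hamilton--Ivey estimate on $\M^j$ gives $X\le(1+o(1))R/\log R$ as $R\to\infty$, while $aF(R/a)\sim2R/\log R$. Thus $\Rm\in a\K$ outside a compact subset of $\M^j_{[t_j,2T]}$. By the maximum principle, $\M^j$ preserves the condition $\Rm\in a\K$. Surgery preserves it by Lemma \ref{cap}(a).

Step (A) changes $\Rm$ by at most $C\eta Dh^{-2}$. Since $a\K+b\K=(a+b)\K$, it increases $a$ by at most $C\eta Dh^{-2}$. Starting from $a=1$, we obtain $a\le2$ by induction and \eqref{small}. At each stage, step (B) gives $R\le2Dh^{-2}$, hence $|\Rm|\le CDh^{-2}$, so the flow exists for the time $\tau$ and its maximal curvature at most doubles. The volume bound follows from $R\ge-6$, \eqref{small} and Lemma \ref{cap}(b).
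\end{proof}

\begin{lemma}\label{local}
The following hold up to the time to which a hybrid flow is controlled.
\begin{itemize}
\item[(a)] For $t\le1$ we have $\rho>2$. At points with $\rho<1$ we have $R\ge c\rho^{-2}$, the injectivity radius is at least $c\rho$, and $|\nabla^l\Rm|\le C\rho^{-2-l}$ for $l\le10$.
\item[(b)] We have $|\nabla\rho_1|\le C$ and, between jumps, $|\partial_t\rho_1^2|\le C$. For $t\ge1$, the ball $B(y,c\rho_1(y))$ can be traced back for the time $c\rho_1(y)^2$, or until it contains a new point. During this time $\rho_1$ changes at most by a factor $2$.
\item[(c)] Suppose that $B(y,\sigma)$ can be traced back for a time $\ell\sigma^2$, $0\le\ell\le1$, with $\rho_1\ge\sigma$. Let $k\le m-2$. If $\ell>0$, then $|\nabla^k\Rm|(y)\le C(k,\ell)\sigma^{-2-k}$. If $|\nabla^l\Rm|\le K\sigma^{-2-l}$ for $l\le k$ at the beginning of the interval, then $|\nabla^k\Rm|(y)\le C(k,K)\sigma^{-2-k}$.
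\end{itemize}
\end{lemma}

\begin{proof}
The total change of $|\Rm|$ in all jumps is at most $Ch$. The first claim in (a) follows from this and the doubling time estimate. The others follow from Perelman's compactness theorem for $\kappa$-solutions, which are uniformly noncollapsed except for the quotients $S^3/\Gamma$. Such a quotient can occur only as a connected summand of $M$, so $|\Gamma|$ is bounded in terms of $M$. Part (b) follows from (a) and the evolution equation of $\Rm$.

For (c) we check that Shi's argument \cite{Shi} survives the jumps. On $\{\rho\ge1/2\}$, the function $G=|\nabla\Rm|^2+C'|\Rm|^2$ satisfies $(\partial_t-\Delta)G\le C-G$. It is bounded initially and, by (a), near the boundary of this set. At a jump,
\begin{equation}\label{jump}
G^+\le(1+C\eta)G^-+C\eta .
\end{equation}
The maximum principle, \eqref{small} and (a) give $|\nabla\Rm|\le C\rho_1^{-3}$ everywhere. Consequently, after scaling to $\sigma=1$, a fixed cutoff function $\phi$ on the traced ball keeps a bounded $C^2$ norm.

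Suppose that the derivatives of $\Rm$ of order less than $k$ are bounded on the support of $\phi$ for $t\ge t'$. Then
$$
G=(t-t')\phi^2|\nabla^k\Rm|^2+C'|\nabla^{k-1}\Rm|^2
$$
satisfies $(\partial_t-\Delta)G\le C$ there. It satisfies \eqref{jump} because $k+2\le m$. So $G$ is bounded, and induction on $k$, on shrinking balls and time intervals, gives the first estimate. For the second estimate, omit the factor $t-t'$ and use the whole interval.
\end{proof}

\subsection{Blow-up limits of controlled flows}

In this subsection we prove the following two lemmas. Their constants depend only on $M$ and $p$.

\begin{lemma}\label{improve}
For every sufficiently small $\gamma$ there are $\sigma_0,h_1>0$, independent of $D$, such that if $h\le h_1$ and $Y^j$ is controlled up to time $s$, then its time $s$ slice is $\eps$-canonical below scale $\sigma_0$.
\end{lemma}

\begin{lemma}\label{necks}
For every sufficiently small $\gamma$ there are $D$ and $h_2>0$ such that if $h\le h_2$ and $Y^{j-1}$ is controlled up to time $t_j$, then
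\begin{equation}\label{discard}
R\ge D^{-1}h^{-2}\quad\text{on all pieces discarded at time }t_j .
\end{equation}
\end{lemma}

Both rest on a compactness statement. In it the data $g^0,T,D,\theta$ may vary along the sequence, subject to the normalizations above.

\begin{lemma}\label{compact}
Let $Y_i$ be hybrid flows with $h_i\to0$, controlled up to times $s_i$. Let $x_i$ be points at time $s_i$ with $\rho(x_i)\to0$. Assume that either
$$
\text{\rm(I) }\ \gamma_i\to0,\qquad\text{or}\qquad\text{\rm(II) }\ \gamma_i\ \text{is constant}.
$$
Rescale so that $\rho(x_i)=1$. Then a subsequence of the pointed time $s_i$ slices converges in $C^8$ to a complete manifold $Z$ of bounded nonnegative curvature. In case {\rm(I)}, and in case {\rm(II)} if $Z$ contains a line, $Z$ is a slice of a $\kappa$-solution. The convergence is then smooth in case {\rm(I)} and holds in $C^{m-2}$ in case {\rm(II)}.
\end{lemma}

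\begin{proof}
Shift $s_i$ to $0$. We pass to subsequences without comment. By Lemma \ref{local}, regions of bounded curvature and bounded diameter containing $x_i$ converge, together with their traces as far as the curvature stays bounded. The limits solve \eqref{RF} by \eqref{small}. They have nonnegative curvature by Lemma \ref{pinch}, since $F(R)=o(R)$.

\emph{Step 1: the curvature is bounded at bounded distance from $x_i$.} Otherwise, take a limit on the largest ball inside which local bounds hold. It contains a geodesic as in (F1). A diagonal argument gives points $z_i$ with $\rho(z_i)/\rho(x_i)\to0$ such that the rescaled balls $B(z_i,c\rho(z_i))$ converge to an open subset of a nonflat cone. By (F1), these balls cannot be traced back for a time comparable to $\rho(z_i)^2$. By Lemma \ref{local}(b), their traces therefore contain new points after a time $o(\rho(z_i)^2)$.

In case (I), Lemma \ref{cap}(c) now shows that the piece of the cone embeds isometrically in the Bryant soliton or the cylinder. This is impossible: the soliton has no flat planes, and the cylinder has constant scalar curvature. In case (II), new points have $\rho$ comparable to $h_i$. But we may choose the diagonal sequence so that $\rho(z_i)/h_i\to\infty$ if $h_i/\rho(x_i)\to0$, and otherwise $\rho(z_i)/h_i\to0$. This is again a contradiction.

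Hence the limit $Z$ is complete. Its curvature is bounded by (F2).

\emph{Step 2: backward extension.} Consider the numbers $b\ge0$ such that every ball $B(x_i,A)$ can, for large $i$, be traced back over $[-b,0]$ with a curvature bound independent of $A$. Let $a$ be their supremum, for a subsequence along which it cannot be increased. If $a>0$, we obtain a complete flow on $Z\times(-a,0]$. If $a=\infty$, this flow is a $\kappa$-solution, since the bound on the injectivity radius in Lemma \ref{local}(a) gives noncollapsing at all scales.

Suppose that $0<a<\infty$. We claim that the curvature is bounded on $Z\times(-a,0]$; the constants in this paragraph depend on the limit flow. Hamilton's Harnack inequality gives $R\le C/(t+a)$. The distance distortion estimate \cite[Lemma 8.3]{Per1} then gives $d_t\le d_0+C$. Thus $B_0(y,1)\subset B_t(y,L)$ for a fixed $L$. Volumes increase backward in time, so the volume of $B_t(y,L)$ is bounded below, uniformly in $y$ and $t$. By (F3), this ball contains a point with $\rho\ge c$. If $\rho(y,t)$ were not bounded below, a diagonal sequence based at such points would contradict Step 1. This proves the claim.

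Now let $0\le a<\infty$. By the curvature bound and Lemma \ref{local}(b), only new points can obstruct a further extension. Hence for each $k$ there are $A_k\ge k$ and $a_k\in[a,a+1/k]$ with the following property. The ball $B(x_i,A_k)$ can be traced back, with a curvature bound independent of $k$, to a time tending to $-a_k$ at which its trace contains a new point $y_i$.

\emph{Step 3: case {\rm(I)} with $a<\infty$.} By Lemma \ref{cap}(c), the traces at these times converge smoothly to a subset of a Bryant soliton or a cylinder. Letting $k\to\infty$, we find that the limit metric at time $-a$ is a Bryant soliton or a cylinder. Complete Ricci flows of bounded curvature are determined by their initial data \cite{CZ}, so the same holds at time $0$.

\emph{Step 4: case {\rm(II)}.} Suppose that $Z$ contains a line and $a<\infty$. The rescaled $h_i$ is bounded above and below by Lemma \ref{cap}(b). Consider the cap containing $y_i$. By Lemma \ref{local}, for a time $c(\gamma)h_i^2$ and as long as no part of it is discarded, its diameter stays below $h_i/(5\delta)$ and the sectional curvatures at its tip stay nearly equal.

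Suppose that a part of the cap is discarded during this time, no later than time $0$. Since $y_i$ survives, a central sphere meets the cap. The whole cap then lies in a $\delta$-neck, which is impossible at the tip. So the cap survives for this time, or until time $0$ if that comes first.

Taking $k$ large, we find a point of positive sectional curvature in the limit, at time $0$ or at a time in $(-a,0)$. By the strong maximum principle there is such a point at time $0$. This contradicts the splitting theorem. Hence $a=\infty$.

The convergence of higher derivatives follows from Lemma \ref{local}(c). Its second estimate is needed only in case (I) with $a=0$, where Lemma \ref{cap}(c) supplies the initial bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{improve}]
Otherwise there are $\gamma_i\to0$, $h_i\to0$, and points $x_i$ with $\rho(x_i)\to0$ which are not $\eps$-canonical. This contradicts case (I) of Lemma \ref{compact}.
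\end{proof}

\begin{proof}[Proof of Lemma \ref{necks}]
Otherwise there are $D_i\to\infty$, $h_i\to0$, and pieces containing both a point with $h_i^2R\to\infty$ and a point with $h_i^2R<1/D_i$. These two points lie outside the chosen necks. Join them by a shortest path within the piece. This path avoids the middle halves of the chosen necks, because a path that enters so far and returns can be shortened. In particular it is a geodesic. Choose a point $x_i$ on it with $R=2h_i^{-2}$.

Apply case (II) of Lemma \ref{compact}; the metrics $\tilde g_j$ and $g_j^-$ have the same limit $Z$. The endpoints of the path go to infinity. So $Z$ is noncompact, and the path converges to a complete geodesic.

We claim that this geodesic is a line. If not, two points of the path at bounded distance from $x_i$ are joined by a shorter minimizing segment, which must meet a central sphere. By the soul theorem, every embedded sphere in $Z$ separates. The segment therefore runs from one boundary sphere of the middle half of this neck to the central sphere, and later returns to the same boundary sphere. This contradicts its minimality.

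Thus $Z$ is a slice of a $\kappa$-solution containing a line, hence a round cylinder. A chosen neck at bounded distance from $x_i$ would separate the ends of $Z$, and the path would cross it. So there is no such neck. Since $m-2\ge2/\delta$, for large $i$ the point $x_i$ is the center of a $(\delta/2)$-neck disjoint from all chosen necks. This contradicts (B).
\end{proof}

\subsection{Global error estimates}\label{global}

We fix $\gamma\le\eps$ so small that Lemmas \ref{improve} and \ref{necks} apply, and then fix $D$. We also need $\gamma$ to be small in terms of $\eps$ in the proof of Lemma \ref{induct}. The next lemma will keep long compositions of maps away from the high curvature regions.

\begin{lemma}\label{scale}
There are $c_1,\beta_1,C_1>0$ with the following property. If $x$ lies in a controlled slice and $\Phi$ embeds $B=B(x,c_1\rho_1(x))$ into a controlled slice with distortion at most $\beta_1$, then
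$$
C_1^{-1}\rho_1(x)\le\rho_1\circ\Phi\le C_1\rho_1(x)\quad\text{on }B.
$$
\end{lemma}

\begin{proof}
Let $y=\Phi(x)$, and suppose that $\rho_1(y)<c_2\rho_1(x)$. Put $s=c_1\rho(y)/2$, and let $v$ be the volume of $B(y,s)$ divided by that of a Euclidean $s$-ball. Lemma \ref{local}(a) and the volume expansion of small balls give $v\le1-cc_1^2$.

On the other hand, $\Phi^{-1}$ lifts through $\exp_x$ to an embedding of $B(y,s)$ into $T_x$. Its image contains the ball of radius $(1-\beta_1)s$. Using the pulled-back metric there, we find
$$
v\ge1-C\beta_1-Cs^2\rho_1(x)^{-2}\ge1-C\beta_1-Cc_1^2c_2^2 .
$$
This is a contradiction if $c_2$ is small, independently of $c_1$, and $\beta_1\ll c_1^2$. Exchanging $x$ and $y$ excludes $\rho_1(x)<c_2\rho_1(y)$ in the same way. Finally, take $c_1\ll c_2$ and use $|\nabla\rho_1|\le C$.
\end{proof}

From now on constants may depend also on $g^0$, $T$ and $\theta$, but not on $h$ or $j$.

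Suppose that \eqref{discard} holds at time $t_k$, and that $Y^{k-1}$ and $Y^k$ are controlled up to a time $s\in[t_k+h,2T]$. At time $t_k$, the identity of the kept pieces compares $\M^{k-1}$ with $\M^k$. Its distortion is at most $2\eta$ in either direction, and it omits only points with $\rho\le Ch$.

Multiply the metrics by $2T/(s-t_k)\ge1$ and apply Theorem \ref{BKthm} with $S=2T$. For $r$ take the rescaled length $C_2h$. This is at most $1$ for small $h$. If $C_2$ is large, the hypotheses hold because $2E=p+2$. Scaling back, we obtain time-preserving embeddings from $\M^{k-1}$ to $\M^k$ and from $\M^k$ to $\M^{k-1}$, over $[t_k,s]$. They are defined on $\{\rho>C_2h\}$, and have
\begin{equation}\label{onestep}
\text{distortion}\ \le\ Ch^{p+2}\Big(|\Rm|+\frac{2T}{s-t_k}\Big)^{1+p/2}.
\end{equation}
When $s=2T$, we call their restrictions to time slices \emph{links}. The distortion of a link is at most $Ch^{p+2}\rho_1^{-p-2}$.

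\begin{lemma}\label{chain}
If $nh^{p+2}\rho_1(x)^{-p-2}\le c$, then any composition of $n$ consecutive links is defined on $B(x,c_1\rho_1(x))$, and its distortion there is at most $Cnh^{p+2}\rho_1(x)^{-p-2}$.
\end{lemma}

\begin{proof}
As long as the partial composition has distortion at most $\beta_1$, Lemma \ref{scale} gives $\rho_1\ge\rho_1(x)/C_1$ on its image. So the next link is defined there and adds at most $Ch^{p+2}\rho_1(x)^{-p-2}$ to the distortion. For small $c$ the threshold $\beta_1$ is never reached.
\end{proof}

\begin{lemma}\label{induct}
For sufficiently small $h$ and all $t_j\le T$, the bound \eqref{discard} holds, and $Y^j$ is $\eps$-canonical below scale $2$ on $[0,2T]$.
\end{lemma}

\begin{proof}
The flow $Y^{-1}$ has the second property by \eqref{norm}. Suppose that the lemma fails along a sequence $h\to0$, and let $j=j(h)\ge0$ be the first index of failure. Then \eqref{discard} holds at $t_j$ by Lemma \ref{necks}.

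We first show that $N_j$ is $\frac32\eps$-canonical below scale $\frac32$. A kept point $y$ with $\rho(y)<\frac32$ was $\eps$-canonical for $g_j^-$. If its canonical neighborhood meets no capped sphere, the assertion follows from \eqref{cons}. Otherwise $\rho(y)\le C(\eps)h$, by the compactness of $\kappa$-solutions, and $y$ lies within distance $C(\eps)h$ of a cap. For such points, and for the new points, the assertion follows from Lemma \ref{cap}(c) if $\gamma$ is small in terms of $\eps$.

The flow $\M^j$ is $\eps$-canonical below some positive scale, which may depend on $h$. So the points with $\rho<2$ that are not $\eps$-canonical lie in a compact set. Choose such a point $x$ whose time $s\ge t_j$ is sufficiently close to the infimum of their times. By continuity and the preceding paragraph, $Y^j$ is controlled up to time $s$. Lemmas \ref{improve} and \ref{local}(a) give
$$
\sigma_0\le\rho(x)<2,\qquad s\ge1 .
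$$

We now compare with the exact solution. Fix a small $\sigma>0$. The compact set $\{\rho_1\ge\sigma\}\subset\M^j_s$ embeds into $\M^{j-1}_s$ with distortion $o(1)$ as $h\to0$. If $s-t_j\ge h$, this follows from \eqref{onestep}. If $s-t_j<h$, trace the set back to time $t_j$ and then follow it forward in $\M^{j-1}$; this is possible by Lemma \ref{local}(b).

By the minimality of $j$, the links between $\M^{j-1},\dots,\M^0,\M$ exist. There are at most $Ch^{-2}$ of them. Lemmas \ref{scale} and \ref{chain} therefore give an embedding
$$
\Theta:\ \{\rho_1\ge\sigma\}\cap\M^j_s\longrightarrow\M_s
$$
with distortion $o(1)$, which changes $\rho_1$ at most by a factor $C_1$. Along a subsequence, $\Theta(x)$ converges to a point $x_\infty\in\M_{[0,2T]}$.

The boundary of the image of $\Theta$ lies in $\{\rho_1\le C_1\sigma\}$. So the image contains the component of $\{\rho_1>C_1\sigma\}$ through $\Theta(x)$. Lemma \ref{local}(b)--(c) bounds the derivatives of the curvature up to order $m-2$ on $\{\rho_1\ge\sigma\}$, because new points have $\rho\le Ch$. Letting $\sigma\to0$ slowly, we conclude that $(\M^j_s,x)$ subconverges in the pointed $C^{m-2}$ sense, on compact subsets, to the component of the slice of $\M$ through $x_\infty$.

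In particular $\rho(x_\infty)\le2$, so $x_\infty$ is $(\eps/4)$-canonical by \eqref{norm}. Since $m-2\ge1/\eps$, the point $x$ is $\eps$-canonical for small $h$. This contradicts its choice.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Part (i) is contained in Lemma \ref{pinch}. By Lemma \ref{induct}, all links exist. Let $\Psi_j$ be the composition of the $j+1\le Ch^{-2}$ links from $\M_{t_j}$ to $N_j$, and let $\Phi_j$ be the composition in the opposite direction. Lemma \ref{chain} applies to both at all points with $\rho_1\ge ch^{1/2}$, and gives distortion at most $Ch^p\rho_1^{-p-2}$. This proves (ii).

The map $\Phi_j$ sends the balls $B(y,c_1)$ with $\rho(y)\ge1$ almost isometrically into a fixed compact subset of $\M$. Their volumes are therefore bounded below. Together with Lemma \ref{local}(a), this shows that
\begin{equation}\label{inj}
{\rm inj}\ge c\rho_1\quad\text{for the metrics $g_j$ and, in the same way, $g_j^-$.}
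\end{equation}

For (iii), let $y\in N_j$ with $\sigma=\rho_1(y)\ge C_3h^{1/2}$. Let $B=B(y,c_3\sigma)$, where $c_3$ is small, and put $H=\Psi_j\circ\Phi_j$. For $k\le C\sigma^{-3}$, the iterate $H^k$ consists of at most $Ch^{-2}\sigma^{-3}$ links, and
$$
h^p\sigma^{-p-5}\le h^{(p-5)/2}\to0 .
$$
By Lemma \ref{chain}, these iterates are defined and almost isometric on $B$. By \eqref{inj} and the volume bound in Lemma \ref{pinch}, their images cannot all be disjoint. As $H$ is injective, there are $y'\in B$ and $k\ge1$ with $H^k(y')\in B$.

The point $x=\Phi_j(H^{k-1}(y'))$ satisfies $\Psi_j(x)\in B$, and $\rho_1(x)\ge\sigma/C_1$ by Lemma \ref{scale}. If $c_3$ is small, then $\Psi_j(B(x,c_1\rho_1(x)))$ contains $y$. If $C_3$ is large, this ball lies in the domain specified in (ii). This proves (iii). \qed

\section{Proof of Theorem \ref{algo}}

In this section lengths are measured in units of $h$, so that the time step is $\theta$. The word \emph{bounded} refers to constants depending only on $M$ and $p$. We take the parameters to be rational and put $k=m+10$.

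A \emph{table} of accuracy $\beta$ for a Riemannian manifold is a $\beta$-dense set, of size polynomial in $1/(h\beta)$, with the values of $\min(d,1)$ on it up to an error $\beta$. A \emph{presentation} is an atlas of at most $h^{-4}$ charts with a partition of unity $\{\lambda_\alpha\}$, subject to two conditions.
\begin{itemize}
\item The multiplicity of the atlas and the inverse of its Lebesgue number are bounded. So are the $C^k$ norms of the transition maps, the $\lambda_\alpha$, the metric and its inverse.
\item These functions and their derivatives of order less than $k$ can be evaluated to any accuracy $\beta$ in time polynomial in $1/(h\beta)$.
\end{itemize}
One time step of the algorithm is
$$
\text{table of }g_j^-\ \to\ \text{presentation of }\tilde g_j\ \to\ \text{presentation of }g_j\ \to\ \text{table of }g_{j+1}^- .
$$
All tables have the same accuracy, a fixed power of $h$, and nothing else is passed to the next step.

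Assume that the earlier steps satisfy (A)--(B). Lemma \ref{pinch}, Shi's estimates and \eqref{inj} show that, for small $h$, the metric $g_j^-$ has volume $O(h^{-3})$, injectivity radius bounded below, and bounded $|\nabla^l\Rm|$ for each fixed $l$. These bounds do not depend on $j$ or on the earlier presentations. It is therefore enough to carry out each of the three operations in polynomial time.

\subsection{Reconstruction from a table}

We recover a smooth manifold as the zero set of a section built from averaged projections, as in \cite{FMN}. Write $N=N_{j-1}$ and fix a small $s>0$. From the table choose a maximal $s$-separated set $\{x_\alpha\}$. For each $\alpha$ choose three tabulated points at distance about $\sqrt s$ from $x_\alpha$, in nearly orthogonal directions. The distances to them, minus their tabulated values at $x_\alpha$, form a nearly isometric chart $u_\alpha$ on $B(x_\alpha,100s)$ with bounded derivatives.

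Let $\chi$ be a cutoff function on $\R^3$ which equals $1$ for $|u|\le5s$ and $0$ for $|u|\ge6s$. Then
$$
I=\big(\chi(u_\alpha),\ \chi(u_\alpha)u_\alpha\big)_\alpha
$$
embeds $N$ into a Euclidean space with coordinates $z=(z_\alpha^0,z_\alpha')_\alpha$. Near $I(N)$ take an explicit partition of unity $\lambda_\alpha(z)$ supported in $\{z_\alpha^0>0.9,\ |z_\alpha'|<3s\}$. On $I(N)$ we have $z_\alpha'=u_\alpha$ in this set. Put
$$
I_\alpha=I\circ u_\alpha^{-1},\qquad P_0(z)=\sum_\alpha\lambda_\alpha(z)I_\alpha(z_\alpha').
$$
The map $P_0$ is the identity on $I(N)$. There $DP_0$ is a convex combination of projections onto the tangent space, so it is itself such a projection.

The table gives $I_\alpha$, and the squared distance in the chart $u_\alpha$, on an $O(\beta)$-dense set with error $O(\beta)$. Mollify piecewise constant interpolants of these data at a scale $\mu$, where $\beta=\mu^{k+4}$. The results are accurate to $O(\mu)$ in $C^{k+3}$. Let $P$ be the corresponding approximation of $P_0$. Let $\tilde g_\alpha$ be the approximation of the metric obtained from the Hessian of half the squared distance on the diagonal.

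Let $\Pi(z)$ be the spectral projection of $DP(z)$ for the eigenvalues near $0$. In a small neighborhood of $I(N)$ define
$$
\tilde N=\{z:\ \Pi(z)(P(z)-z)=0\},\qquad \tilde g=\sum_\alpha\lambda_\alpha\,(z_\alpha')^*\tilde g_\alpha .
$$
For $P=P_0$, this section of the bundle ${\rm range}\,\Pi$ vanishes transversally and exactly on $I(N)$. Near any point, $P$ depends on boundedly many coordinates and takes its values in them, and the other coordinates vanish on $\tilde N$. So the implicit function theorem applies with bounded constants. It shows that $\tilde N$ is a smooth normal graph over $I(N)$, of size $O(\mu)$ in $C^{k+1}$.

The pullback of $\tilde g$ is thus $O(\mu)$-close to $g_j^-$ in $C^k$. For $\mu\le h^{p+m+3}$ this gives \eqref{cons} in the original units. The maps $z_\alpha'$ are the charts of a presentation of $\tilde N$. Evaluating it requires only quadrature and the solution of nondegenerate equations in a bounded number of variables.

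\subsection{Surgery}

Regard the inverse of a neck as a map into $S^2\times\R\subset\R^4$. For a $(\delta/2)$-neck, this map has bounded $C^{[2/\delta]}$ norm in the charts. By the theorems of Arzel\`a--Ascoli and Weierstrass, there is a fixed finite list of rational polynomial maps $q:\R^3\to\R^4$ with the following property. On $|z|\le3/(2\delta)$, every such inverse is approximated in $C^{[1/\delta]+1}$, to a prescribed fixed accuracy, by a map $\sum_\alpha\lambda_\alpha q_\alpha(z_\alpha')$ with all $q_\alpha$ from the list. We compose these maps with the radial projection onto $S^2\times\R$.

Visit the points $x_\alpha$ in turn and test the boundedly many candidates near each of them. Accept a candidate if a computation of fixed precision verifies that it restricts to the inverse of a $\delta$-neck disjoint from those already accepted. If some $(\delta/2)$-neck were disjoint from all accepted necks, one of the candidates would have passed this test with a fixed margin. So the accepted necks satisfy (B).

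The pieces are found from the adjacency of the charts, and $\sup R$ is computed on each of them to within $D/4$. The cap is one fixed model, whose profile comes from an ordinary differential equation and can be evaluated in polynomial time. Attaching it in the neck coordinates gives a presentation of $(N_j,g_j)$.

\subsection{The flow step}

Let $\nabla$ be the connection of $g_j$. The Ricci--DeTurck flow with background $g_j$ is isometric to the Ricci flow. Writing it as $g_j+w$, we have
$$
\partial_tw=\F(w):=\nabla_a\big((g_j+w)^{ab}\nabla_bw\big)+Q(x,w,\nabla w),\qquad w(0)=0 .
$$
If $\theta\le c/D$, then $\frac12g_j\le g_j+w\le2g_j$ on $[0,\theta]$ by \cite{Shi}. Parabolic regularity bounds $w$ in $C^6$ in space and in $C^2$ in time.

Let $J$ be defined by convolution at a scale $\mu$ in each chart, patched together by the $\lambda_\alpha$. Use a smooth, compactly supported kernel with integral $1$ and with vanishing moments of orders $1$, $2$ and $3$. Both $J$ and its $L^2$ adjoint $J^*$ approximate the identity to order $\mu^4$. With $\Delta t\approx\mu^4$ dividing $\theta$, compute
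$$
w^0=0,\qquad w^{n+1}=w^n+\Delta t\,\big(J^*\F(Jw^n)+r^n\big).
$$
Here $w^n$ is stored as $\sum_\alpha\lambda_\alpha w_\alpha^n$, where the $w_\alpha^n$ are rational and piecewise constant on a grid. The term $r^n$ collects the errors of sampling, quadrature and rounding. If the grid size and the precision are a sufficiently high fixed power of $\mu$, then $|r^n|\le\mu^4$.

Let $e^n=w^n-w(n\Delta t)$, and let $\|\cdot\|$ denote the $L^2$ norm. We show by induction that $\|e^n\|\le\mu^3$. Under this hypothesis, $u=Je^n$ satisfies $\|u\|_{C^1}\le C\mu^{-5/2}\|e^n\|\le C\mu^{1/2}$. Put $d^n=\F(Jw^n)-\F(Jw(n\Delta t))$. Integration by parts gives
$$
(J^*d^n,e^n)=(d^n,u)\le-c\|\nabla u\|^2+C\|u\|\,\|u\|_{H^1}\le C\|e^n\|^2,\qquad \|J^*d^n\|\le C\mu^{-2}\|e^n\| .
$$
The truncation error is $O(\mu^4)$ pointwise, and the volume is at most $h^{-4}$. Hence
$$
\|e^{n+1}\|\le(1+C\Delta t)\|e^n\|+C\Delta t\,\mu^4h^{-2}.
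$$
It follows that $\|e^{n+1}\|\le C\mu^4h^{-2}$, which is at most $\mu^3$ if $\mu\le h^3$. This closes the induction.

At the final time, $g_j+Jw^n$ is uniformly $O(\mu^{1/2})$-close to a metric isometric to $g_{j+1}^-$. Take $\mu$ to be a sufficiently high fixed power of $h$. Shortest paths in a graph of nearby sample points then give a table of the required accuracy. The table of $g_0^-=g^0$ is obtained from the input in the same way.

Each of the three operations has cost polynomial in $1/h$, uniformly in $j$, and there are $O(h^{-2})$ time steps. This proves Theorem \ref{algo}. \qed

\end{document}
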